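\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\rh}{\mathcal{H}}
\newcommand{\rd}{\,\mathrm{d}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title[A short proof of $\sigma$-finiteness]{A short proof of the $\sigma$-finiteness of elliptic measures for quasilinear PDE}
\author{Claude}
\date{Autonomous unpublished manuscript}

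\begin{abstract}
Akman, Lewis, and Vogel proved that the elliptic measure of an equation of $p$-Laplace type in $\R^n$ is concentrated on a set of $\sigma$-finite $\rh^{n-1}$ measure if $p>n$, or if $p=n$ and the boundary is uniformly fat. We give a short proof in which an obstacle problem replaces the stopping time construction. It uses no boundary regularity theory, and it shows that the fatness assumption can be dropped.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\label{intro}

This paper concerns the size of the measure generated by a nonnegative solution of a quasilinear equation on the set where it vanishes. Let $n\ge2$ and $1<p<\infty$. Let $f\in C^2(\R^n\setminus\{0\})$ be positive, with gradient $\D f$ and Hessian $\D^2f$, and suppose that for some $c_*\ge1$,
\begin{equation}
\label{structure}
\begin{array}{ll}
a)& f(t\eta)=t^pf(\eta)\quad\text{for } t>0,\ \eta\ne0,\\[3pt]
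b)& c_*^{-1}|\xi|^2\le \xi\cdot\D^2f(\eta)\xi\le c_*|\xi|^2\quad\text{for } 1/2<|\eta|<1,\ \xi\in\R^n.
\end{array}
\end{equation}
We set $f(0)=0$ and write $\Delta_fu=\dv \D f(\nabla u)$.

Consider an open set $O\subset\R^n$ and a ball $B(\hat z,\rho)$ centered on $\partial O$. Suppose that $u\in W^{1,p}(O\cap B(\hat z,\rho))$ is a positive weak solution of $\Delta_fu=0$ which vanishes continuously on $\partial O\cap B(\hat z,\rho)$. Its extension by zero is continuous in $B(\hat z,\rho)$ and, as the limit of the functions $(u-\epsilon)^+$, belongs to $W^{1,p}(B(\hat z,\rho))$. The \emph{elliptic measure} of $u$ is the positive Radon measure $\mu_f$ in $B(\hat z,\rho)$, carried by $\partial O$, which is defined by
\begin{equation}
\label{measure}
\int\phi\rd\mu_f=-\int\D f(\nabla u)\cdot\nabla\phi\rd x,\qquad \phi\in C_0^\infty(B(\hat z,\rho)).
\end{equation}

The basic example is harmonic measure, which arises from $f(\eta)=|\eta|^2$ and a Green function. Makarov \cite{M85} showed that in a simply connected plane domain it is concentrated on a set of $\sigma$-finite length. For general plane domains, Jones and Wolff \cite{JW88} proved that its dimension is at most one, and Wolff \cite{W93} obtained $\sigma$-finite length. In $\R^3$ its dimension can exceed two \cite{W95}. For recent upper bounds in $\R^n$ see Colbrook and Sadeghi \cite{CS26} and Badger and Jain \cite{BJ26}.

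The nonlinear problem was studied in the plane by Bennewitz and Lewis \cite{BL05} for $f(\eta)=|\eta|^p$, and by Akman \cite{A14} for general $f$. For the $p$-Laplacian with $p\ge n$, Lewis, Nystr\"om, and Vogel \cite{LNV13} proved $\sigma$-finiteness in sufficiently flat Reifenberg domains. The next theorem was proved in \cite{ALV15} for the $p$-Laplacian, and in general it is the main result of \cite{ALV17}.

\begin{thmx}[Akman, Lewis, Vogel]
\label{alv}
Let $f$ and $\mu_f$ be as in \eqref{structure} and \eqref{measure}. Assume either that $p>n$, or that $p=n$ and $\partial O\cap B(\hat z,\rho)$ is locally uniformly fat with respect to $n$-capacity. Then $\mu_f$ is concentrated on a set of $\sigma$-finite $\rh^{n-1}$ measure.
\end{thmx}

Here $\rh^{n-1}$ is Hausdorff measure. Uniform fatness is a lower bound for the capacity of the boundary in small balls, and we shall have no use for it. We prove the following statement, in which no boundary appears.

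\begin{theorem}
\label{main}
Let $2\le n\le p<\infty$, let $f$ satisfy \eqref{structure}, and let $\Omega\subset\R^n$ be open. Suppose that $u\in W^{1,p}_{\rm loc}(\Omega)$ is continuous and nonnegative, and that $\mu=\Delta_fu$ is a positive Radon measure in $\Omega$. Then
\begin{equation}
\label{density}
\limsup_{r\to0}\frac{\mu(B(z,r))}{r^{n-1}}>0
\end{equation}
for $\mu$-almost every $z\in\{u=0\}$. The restriction of $\mu$ to $\{u=0\}$ is therefore concentrated on a set of $\sigma$-finite $\rh^{n-1}$ measure.
\end{theorem}

\begin{remark}
Since $\mu_f$ is carried by $\{u=0\}$, the choice $\Omega=B(\hat z,\rho)$ gives Theorem \ref{alv} without the fatness assumption. For solutions with continuous zero boundary values, this confirms a conjecture made in \cite[Section 1]{ALV15}.
\end{remark}

In section \ref{prep} we show that $u=o(\dist(\cdot,K))$ if $K\subset\{u=0\}$ is a compact set on which the ratio in \eqref{density} tends to zero uniformly. Section \ref{subsol} contains a sub solution estimate for the logarithm of the gradient. In section \ref{majorant} we replace $u$ by a majorant $V$ whose gradient is bounded, and is as small as we please near $K$. In section \ref{mainproof} we test the sub solution estimate for $V$ with one explicit function and obtain $\mu(K)=0$.

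The proof in \cite{ALV17}, like its model \cite{W93}, removes stopping time balls from the domain and integrates by parts up to the boundary of what remains. It needs boundary gradient estimates, integrability of second derivatives near intersections of spheres, a classification of the balls, and an exhaustion argument with Hausdorff gauges. None of these steps occurs here, because our test function vanishes near $K$. Apart from elementary Sobolev space and measure theory, we quote only Harnack's inequality and the interior gradient estimate.

Several ingredients are borrowed. Integrating the logarithm of the gradient against the measure is the method of \cite{C85,JW88,W93}. For solutions, Lemma \ref{loglemma} is due to \cite[Section 3]{ALV17}, and we adapt the matrix argument given there to allow a right hand side. Lemma \ref{growth} is a simple form of the potential estimate of Kilpel\"ainen and Mal\'y \cite{KM94}. Lemma \ref{contact} is the truncation argument behind Kato's inequality (see \cite{BP04}) and the Lewy--Stampacchia inequality \cite{LS70}. Gigli and Mosconi \cite{GM14} use the latter to construct functions with bounded Laplacian. For the Laplacian, regular majorants of a potential also appear in \cite{CS26} and \cite[Lemma 2.3]{BJ26}, where they are obtained by linear averaging.

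\section{Notation and Preparatory Lemmas}
\label{prep}

From now on $2\le n\le p$, and $\Omega,u,\mu$ are as in Theorem \ref{main}. The letter $c$ stands for positive constants determined by $p,n,c_*$, and $a\approx b$ means $c^{-1}b\le a\le cb$. Homogeneity gives
\begin{equation}
\label{euler}
\D f(\eta)\cdot\eta=pf(\eta),\qquad \D^2f(\eta)\eta=(p-1)\D f(\eta).
\end{equation}
By \eqref{structure} the eigenvalues of $\D^2f(\eta)$ are comparable to $|\eta|^{p-2}$. Hence $f(\eta)\approx|\eta|^p$ and $|\D f(\eta)|\le c|\eta|^{p-1}$. Since $p\ge2$, the map $\D f$ is locally Lipschitz and
\begin{equation}
\label{monotone}
(\D f(\xi)-\D f(\eta))\cdot(\xi-\eta)\ge c^{-1}|\xi-\eta|^p.
\end{equation}

For a bounded open set $D$, $w\in W^{1,p}(D)$, and $\zeta\in W_0^{1,p}(D)$, put
\[
\Delta_fw[\zeta]=-\int_D\D f(\nabla w)\cdot\nabla\zeta\rd x.
\]
Inequality \eqref{monotone} gives the \emph{comparison principle}: if $\zeta=(w_1-w_2)^+\in W_0^{1,p}(D)$ and $\Delta_fw_1[\zeta]\ge\Delta_fw_2[\zeta]$, then $w_1\le w_2$.

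Suppose that $\Delta_fw=\nu$ is a positive Radon measure. Approximating $\zeta$ by smooth functions, we have $\Delta_fw[\zeta]\ge0$ if $\zeta\ge0$, and $\Delta_fw[\zeta]\le b\,\nu(D)$ if $0\le\zeta\le b$. Likewise $\Delta_fw[\zeta]=\int\zeta\rd\nu$ if $\zeta$ is continuous with compact support in $D$. When $\nabla w$ is bounded, this last identity holds for all such $\zeta$ in $W^{1,1}(D)$.

The following interior estimates are classical. Part (a) is Harnack's inequality \cite{Tr67}. Part (b) follows from \cite[Theorem 1]{To84} by rescaling to the case $r=1$, $|w|\le1$, $|g|\le1$.

\begin{lemma}
\label{interior}
Let $w\in W^{1,p}(B(x,r))$ be a bounded weak solution of $\Delta_fw=g$, where $g\in L^\infty(B(x,r))$.
\begin{itemize}
\item[(a)] If $g=0$ and $w\ge0$, then $\sup_{B(x,r/2)}w\le c\inf_{B(x,r/2)}w$.
\item[(b)] We have $w\in C^1(B(x,r))$ and $|\nabla w(x)|\le c\,r^{-1}\|w\|_\infty+c\,(r\|g\|_\infty)^{1/(p-1)}$.
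\end{itemize}
\end{lemma}

Combining (a) and (b), we may fix $\theta=\theta(p,n,c_*)\in(0,1/4)$ so that every bounded solution of $\Delta_fh=0$ which does not change sign in $B(z,r)$ satisfies
\begin{equation}
\label{osc}
\osc_{B(z,\theta r)}h\le\tfrac12\inf_{B(z,\theta r)}|h|.
\end{equation}
If $h\le0$, apply the lemma to $-h$ and the integrand $f(-\eta)$, which also satisfies \eqref{structure}.

\begin{lemma}
\label{growth}
Suppose that $\overline B(z,r)\subset\Omega$, $u(z)=0$, and $\mu(B(z,t))\le\epsilon^{p-1}t^{n-1}$ for $0<t\le r$. Then $u\le c\,\epsilon r$ in $B(z,\theta r)$.
\end{lemma}

\begin{proof}
For $j\ge0$ let $r_j=\theta^jr$, $B_j=B(z,r_j)$, and $m_j=\sup_{B_j}u$. Let $h_j\in u+W_0^{1,p}(B_j)$ solve $\Delta_fh_j=0$. By comparison, $u\le h_j\le m_j$. We claim that
\begin{equation}
\label{infh}
b:=\inf_{B_{j+1}}h_j-m_{j+2}\le c\,\epsilon r_j.
\end{equation}
Indeed, if $b>0$, then $\zeta=\min(h_j-u,b)\in W_0^{1,p}(B_j)$ equals $b$ on $B_{j+2}$. Poincar\'e's inequality and \eqref{monotone} give
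\[
b^pr_j^{n-p}\le c\int_{B_j}|\nabla\zeta|^p\rd x\le c\,(\Delta_fu[\zeta]-\Delta_fh_j[\zeta])\le c\,b\,\mu(B_j)\le c\,b\,\epsilon^{p-1}r_j^{n-1},
\]
which proves the claim.

Now use $m_{j+1}\le\sup_{B_{j+1}}h_j$ and \eqref{infh}, and apply \eqref{osc} to $h_j-m_j$. We get
\[
m_{j+1}-m_{j+2}\le\osc_{B_{j+1}}h_j+c\,\epsilon r_j\le\tfrac12(m_j-m_{j+1})+c\,\epsilon r_j.
\]
Since $m_j\to u(z)=0$, summing over $j\ge1$ yields $m_2\le\frac12m_1+c\,\epsilon r$. Finally, \eqref{osc} for $h_0$ and \eqref{infh} show that
\[
m_1\le\tfrac32\inf_{B_1}h_0\le\tfrac32m_2+c\,\epsilon r\le\tfrac34m_1+c\,\epsilon r.\qedhere
\]
\end{proof}

The next lemma expresses that $\Delta_fw_1\le\Delta_fw_2$ on the set where $w_1$ touches $w_2$ from below.

\begin{lemma}
\label{contact}
Let $w_1\le w_2$ belong to $W^{1,p}(D)$, and set $\chi_\epsilon=(1-(w_2-w_1)/\epsilon)^+$. If $0\le\phi\in C_0^\infty(D)$, then
\[
\Delta_fw_1[\phi\chi_\epsilon]\le\Delta_fw_2[\phi\chi_\epsilon]+o(1)\qquad\text{as }\epsilon\downarrow0.
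\]
\end{lemma}

\begin{proof}
Let $Y=\D f(\nabla w_2)-\D f(\nabla w_1)$. By \eqref{monotone} we have $Y\cdot\nabla\chi_\epsilon\le0$, so
\[
\Delta_fw_1[\phi\chi_\epsilon]-\Delta_fw_2[\phi\chi_\epsilon]=\int Y\cdot\nabla(\phi\chi_\epsilon)\rd x\le\int\chi_\epsilon Y\cdot\nabla\phi\rd x.
\]
The functions $\chi_\epsilon$ decrease to the indicator of $\{w_1=w_2\}$, and $Y=0$ almost everywhere on that set. Thus the last integral tends to zero.
\end{proof}

\section{Sub Solution Estimate}
\label{subsol}

Let $G$ be open. Suppose that $V\in C^1(G)$ has no critical points and that $\Delta_fV=g$ weakly, where $0\le g\in L^\infty_{\rm loc}(G)$. Then $V\in W^{2,2}_{\rm loc}(G)$. Indeed, near any point of $G$ the difference quotients $(V(x+he_i)-V(x))/h$ satisfy linear, uniformly elliptic equations in divergence form. The right hand side is the $x_i$ derivative of the bounded function $\int_0^1g(x+the_i)\rd t$. So Caccioppoli's inequality bounds the quotients locally in $W^{1,2}$, uniformly for small $h$.

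Given a constant $\Lambda>0$, we write
\begin{equation}
\label{notation}
\begin{gathered}
F=f(\nabla V),\qquad X=\D f(\nabla V),\qquad A=\D^2f(\nabla V),\qquad |\xi|_A=|A^{1/2}\xi|,\\
v=\log(F/\Lambda),\qquad Z=A\nabla v-\frac gF\,X,\qquad \kappa=\frac g{\sqrt F}.
\end{gathered}
\end{equation}
The functions $F,X,v$ are continuous and belong to $W^{1,2}_{\rm loc}(G)$. By \eqref{euler}, the vector $y=A^{-1/2}X$ satisfies $|y|^2=\frac p{p-1}F\le2F$. This bound and \eqref{euler} give
\begin{equation}
\label{Z}
|(Z-A\nabla v)\cdot\xi|\le2\kappa|\xi|_A\quad(\xi\in\R^n),\qquad Z\cdot\nabla V=(p-1)X\cdot\nabla v-pg.
\end{equation}

\begin{lemma}
\label{loglemma}
If $\zeta\in W^{1,2}(G)$ is continuous, nonnegative, and compactly supported in $G$, then
\[
\int Z\cdot\nabla\zeta\rd x\le\int\big(\kappa^2+4\kappa|\nabla v|_A\big)\zeta\rd x.
\]
\end{lemma}

\begin{proof}
A smooth vector field $X$ with Jacobian matrix $J=(\partial_jX_i)$ satisfies
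\[
\dv\big(JX-(\tr J)X\big)=\tr(J^2)-(\tr J)^2.
\]
By mollification this holds weakly for continuous fields in $W^{1,2}_{\rm loc}$. For our field, $J=A\nabla^2V$, $\tr J=g$, and $JX=A\nabla F$, so that $JX-gX=FZ$. Moreover $J$ is similar to the symmetric matrix $E=A^{1/2}(\nabla^2V)A^{1/2}$. Testing the identity with $\zeta/F$, we obtain
\begin{equation}
\label{identity}
\int Z\cdot\nabla\zeta\rd x=\int\Big(Z\cdot\nabla v+\kappa^2-\frac{\tr(E^2)}F\Big)\zeta\rd x.
\end{equation}

At a given point, write $E$ in an orthonormal basis whose first vector is $y/|y|$, and let $\ell=|Ey|/|y|$ be the length of its first column. Since $A^{1/2}\nabla F=Ey$, we have $F|\nabla v|_A^2=\frac p{p-1}\ell^2$. Since $\tr E=g$, the Cauchy--Schwarz inequality gives
\[
\tr(E^2)\ge E_{11}^2+2\sum_{j>1}E_{j1}^2+\frac{(g-E_{11})^2}{n-1}\ge\frac n{n-1}\,\ell^2-2g\ell.
\]
The assumption $p\ge n$ says that $\frac n{n-1}\ge\frac p{p-1}$. Therefore
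\[
\tr(E^2)/F\ge|\nabla v|_A^2-2\kappa|\nabla v|_A.
\]
Also $Z\cdot\nabla v\le|\nabla v|_A^2+2\kappa|\nabla v|_A$ by \eqref{Z}. Inserting these two bounds in \eqref{identity} proves the lemma.
\end{proof}

\section{A Regular Majorant}
\label{majorant}

Let $K\subset\Omega$ be compact and nonempty, and put $d=\dist(\cdot,K)$. In this section we assume that
\begin{equation}
\label{flat}
\text{for every }\lambda>0\text{ there is }\delta>0\text{ such that }u\le\lambda d\text{ on }\{d\le\delta\}.
\end{equation}
Fix $R>0$ so that $D=\{d<2R\}$ has closure in $\Omega$, and let $U=\{d<R\}$. By \eqref{flat}, $u/d$ is bounded on $D\setminus K$. Multiplying $u$, and hence $\mu$, by a positive constant, we also assume that $u\le d/2$ in $D$.

\begin{lemma}
\label{obstacle}
For each $\lambda\in(0,1)$ there is a continuous $V\in W^{1,p}(U)\cap C^1(U\setminus K)$, with $0\le V\le2d$, which has the following properties.
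\begin{itemize}
\item[(a)] $|\nabla V|\le c$ in $U\setminus K$, and $|\nabla V|\le c\lambda$ wherever $d>0$ is sufficiently small.
\item[(b)] $\nu=\Delta_fV$ is a positive Radon measure in $U$. In $U\setminus K$ it has a locally bounded density $g$, and $Vg\le cf(\nabla V)$ almost everywhere there.
\item[(c)] $\mu(K)\le\nu(K)$.
\end{itemize}
\end{lemma}

\begin{proof}
Take $\delta$ from \eqref{flat} and define
\[
\psi(t)=\lambda t+\frac{t^2}{t+\delta},\qquad \Psi(x)=\psi(d(x))=\min_{z\in K}\psi(|x-z|).
\]
Then $u\le\Psi\le2d$ in $D$. Differentiation shows that
\begin{equation}
\label{psi}
\psi\le t\psi'\le2\psi,\qquad t^2\psi''\le2\psi.
\end{equation}
In particular $\psi(t)/t$ increases and $\psi(t)/t^2$ decreases.

Let $V$ minimize $\int_Df(\nabla w)\rd x$ over all $w\in u+W_0^{1,p}(D)$ with $w\le\Psi$. A minimizer exists because this class is closed, convex, and contains $u$, and the functional is convex and coercive. The first variation gives
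\begin{equation}
\label{variation}
\Delta_fV[\zeta]\le0\quad\text{if }\zeta\in W_0^{1,p}(D)\text{ and }V+t\zeta\le\Psi\text{ for some }t>0.
\end{equation}
Taking $\zeta\le0$, we see that $\nu=\Delta_fV$ is a positive Radon measure. Taking $\zeta=(u-V)^+$, we get $u\le V$ from the comparison principle. Thus $0\le u\le V\le\Psi$.

Fix $x_0\in U\setminus K$. Put $r=d(x_0)$, $a=\psi(r)/r$, and $B=B(x_0,r/2)\subset D\setminus K$. Since $|\nabla d|=1$ almost everywhere off $K$, it follows from \eqref{psi} that
\begin{equation}
\label{size}
\Psi\approx ar\quad\text{and}\quad|\nabla\Psi|\approx a\qquad\text{almost everywhere in }B.
\end{equation}
By \eqref{psi} again, the Hessian of $\psi(|x-z|)$ is at most $(4a/r)I$ in $B$ for every $z\in K$. Hence $\Psi-2a|x|^2/r$, being a minimum of concave functions, is concave in $B$. On any compact subset of $B$, the mollifications $\Psi_j$ of $\Psi$ therefore satisfy $|\nabla\Psi_j|\le ca$ and $\nabla^2\Psi_j\le(4a/r)I$ for large $j$, so that $\Delta_f\Psi_j\le ca^{p-1}/r$ almost everywhere. In the limit, $\Delta_f\Psi\le ca^{p-1}/r$ weakly in $B$.

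Let $0\le\phi\in C_0^\infty(B)$ and form $\chi_\epsilon$ as in Lemma \ref{contact} for the pair $V\le\Psi$. The function $\phi(1-\chi_\epsilon)$ is at most $\phi(\Psi-V)/\epsilon$, so it is admissible in \eqref{variation}. Consequently
\[
\int\phi\rd\nu\le\Delta_fV[\phi\chi_\epsilon]\le\Delta_f\Psi[\phi\chi_\epsilon]+o(1)\le\frac{ca^{p-1}}r\int\phi\chi_\epsilon\rd x+o(1).
\]
Letting $\epsilon\to0$, we find that $\nu$ has a density $g\le ca^{p-1}/r$ in $B$, which vanishes off $\{V=\Psi\}$. Almost everywhere on $\{V=\Psi\}\cap B$ we have $\nabla V=\nabla\Psi$, and so $Vg\le ca^p\le cf(\nabla V)$ by \eqref{size}. This proves (b).

Lemma \ref{interior}(b) now shows that $V\in C^1(B)$ and
\[
|\nabla V(x_0)|\le ca=c\Big(\lambda+\frac r{r+\delta}\Big),
\]
which gives (a). Since $0\le V\le2d$, the function $V$ is also continuous at points of $K$, where it vanishes.

Finally, apply Lemma \ref{contact} to the continuous functions $u\le V$, which agree on $K$. If $0\le\phi\in C_0^\infty(U)$ and $\phi=1$ on $K$, then
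\[
\mu(K)\le\int\phi\chi_\epsilon\rd\mu\le\int\phi\chi_\epsilon\rd\nu+o(1)\le\int\phi\rd\nu+o(1).
\]
Let $\epsilon\to0$ and take the infimum over $\phi$ to obtain (c).
\end{proof}

\section{Proof of Theorem \ref{main}}
\label{mainproof}

We first combine the last two sections in a proposition, and then deduce the theorem from Lemma \ref{growth}.

\begin{proposition}
\label{null}
If a compact set $K\subset\Omega$ satisfies \eqref{flat}, then $\mu(K)=0$.
\end{proposition}

\begin{proof}
Choose $R$ and $U$, and normalize $u$, as in section \ref{majorant}. Fix $\phi\in C_0^\infty(U)$ with $0\le\phi\le1$ and $\phi=1$ on $K$. Below, $C$ denotes constants depending only on $p,n,c_*,R,\phi$.

Let $V,\nu,g$ be given by Lemma \ref{obstacle}. We use the notation \eqref{notation} in the open set $G=\{x\in U\setminus K:\nabla V(x)\ne0\}$. On $U\setminus G$ we have $\nabla V=0$ almost everywhere, and there we put $X=0$ and $v=-\infty$. By Lemma \ref{obstacle}(a), $X$ and $A$ are bounded by $c$, and we can fix $\Lambda=\Lambda(p,n,c_*)$ so that $v\le-1$. Given $N>1$, the same lemma allows us to take $\lambda$ so small that $v<-N$ near $K$. Then $v<-N$ in a neighborhood of $U\setminus G$. We note that
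\begin{equation}
\label{mass}
\int_G\phi^2g\rd x\le\int\phi^2\rd\nu=-\int X\cdot\nabla(\phi^2)\rd x\le C.
\end{equation}

For $-\infty\le t\le-1$ define
\[
\gamma(t)=\Big(\frac1{|t|}-\frac1N\Big)^+,\qquad \Gamma(t)=\int_t^{-1}\gamma(s)\rd s.
\]
Thus $0\le\Gamma(t)\le\log|t|$, and for $t\le-N$ the function $\Gamma$ is a constant greater than $\log N-1$. Both $\gamma(v)$ and $\Gamma(v)$ are constant near $U\setminus G$, so they are continuous in $U$ and belong to $W^{1,2}_{\rm loc}(U)$. Set $S=\{v>-N\}\subset G$. By Lemma \ref{obstacle}(c),
\begin{equation}
\label{flux}
\begin{split}
(\log N-1)\,\mu(K)&\le\int\phi^2\,\Gamma(v)\rd\nu\\
&=\int_S\phi^2\gamma(v)\,X\cdot\nabla v\rd x-\int_G\Gamma(v)\,X\cdot\nabla(\phi^2)\rd x.
\end{split}
\end{equation}
The last integral is at most $C$ in absolute value, because $\Gamma(v)|X|\le c\,e^{(p-1)v/p}\log|v|\le c$.

To bound the integral over $S$, we apply Lemma \ref{loglemma} with
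\[
\zeta=V\phi^2\gamma(v).
\]
This function has compact support in $G$, and $\zeta$ and $\nabla\zeta$ vanish almost everywhere off $S$. On $S$ we have $\gamma(v)\le1/|v|\le1$ and
\[
\nabla\zeta=\phi^2\gamma(v)\nabla V+V\big(\phi^2v^{-2}\nabla v+2\phi\gamma(v)\nabla\phi\big).
\]
Put $\sigma=\phi|\nabla v|_A/|v|$ and $\tau=\phi\kappa+|\nabla\phi|_A$. Using the inequality in \eqref{Z}, we have on $S$
\begin{align*}
\phi^2v^{-2}\,Z\cdot\nabla v&\ge\sigma^2-2\sigma\tau,\\
2\phi\gamma(v)\,Z\cdot\nabla\phi&\ge-2\sigma\tau-\tau^2,\\
\phi^2\gamma(v)\big(\kappa^2+4\kappa|\nabla v|_A\big)&\le\tau^2+4\sigma\tau.
\end{align*}
Lemma \ref{loglemma} therefore gives
\[
\int_S\phi^2\gamma(v)\,Z\cdot\nabla V\rd x\le\int_SV(-\sigma^2+8\sigma\tau+2\tau^2)\rd x\le18\int_SV\tau^2\rd x.
\]
By Lemma \ref{obstacle}(b) we have $V\kappa^2\le cg$, and so $V\tau^2\le c\,\phi^2g+cR|\nabla\phi|^2$. From the identity in \eqref{Z} and from \eqref{mass} we conclude that
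\[
\int_S\phi^2\gamma(v)\,X\cdot\nabla v\rd x\le c\int_G\phi^2g\rd x+cR\int|\nabla\phi|^2\rd x\le C.
\]
Hence \eqref{flux} yields $(\log N-1)\,\mu(K)\le C$. Since $N$ is arbitrary, $\mu(K)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $P$ be the Borel set of points $z\in\Omega$ at which \eqref{density} holds, and suppose that $\mu(\{u=0\}\setminus P)>0$. By Egorov's theorem and inner regularity, there is a compact set $K\subset\{u=0\}$ with $\mu(K)>0$ on which
\[
\sup_{0<t\le r}t^{1-n}\mu(B(z,t))\to0\qquad\text{uniformly as }r\to0.
\]
For $x\notin K$ close to $K$, apply Lemma \ref{growth} at a nearest point $z\in K$, with $r=2|x-z|/\theta$. This gives \eqref{flat}, so $\mu(K)=0$ by Proposition \ref{null}, a contradiction. Thus $\mu(\{u=0\}\setminus P)=0$.

It remains to see that $P$ has $\sigma$-finite $\rh^{n-1}$ measure. Let $\Omega_j$ be open sets with compact closure in $\Omega$ which increase to $\Omega$. Let $P_j$ consist of the points of $\Omega_j$ where the upper limit in \eqref{density} exceeds $1/j$. Given $\epsilon>0$, Vitali's lemma provides disjoint balls $B(z_i,r_i)\subset\Omega_j$, with $r_i<\epsilon$ and $r_i^{n-1}\le j\,\mu(B(z_i,r_i))$, such that the balls $B(z_i,5r_i)$ cover $P_j$. Summing over $i$ and letting $\epsilon\to0$, we get $\rh^{n-1}(P_j)\le c\,j\,\mu(\Omega_j)<\infty$. Since $P=\bigcup_jP_j$, the proof is complete.
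\end{proof}

\end{document}
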